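# CHERNOFF'S DISTRIBUTION AND SECOND CLASS PARTICLES FOR A HAMMERSLEY PROCESS IN HIGHER DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We study a version of Hammersley's process in $d$ space dimensions, in which a path collects Poisson points and pays its kinetic energy, and the sources are Poisson hyperplanes. In every dimension, the variance of the flux along the characteristic and the deviation of the exit point are of exact order $n^{2/3}$ at time $n$. For all sufficiently large $d$ we find the limit laws. They are those of cube root estimation theory: the flux and the exit point converge to the maximum, and the location of the maximum, of a Gaussian field minus a paraboloid. For parallel sources, the second class particle converges to Chernoff's distribution. The same limits hold in every dimension if the source intensity tends to infinity, however slowly.

**1. Introduction.** Estimators that converge at rate $n^{1/3}$ typically have as their limit the location of the maximum of a Gaussian process with a quadratic drift, as was shown by Kim and Pollard [15]. The basic example is
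$$\mathcal Z=\operatorname*{argmax}_{z\in\mathbb R}\{W(z)-z^2\},\qquad \mathcal M=\max_{z\in\mathbb R}\{W(z)-z^2\},$$
with $W$ a two-sided Brownian motion. The law of $\mathcal Z$ is Chernoff's distribution [11]. It is symmetric, and Groeneboom [13] expressed its density in terms of Airy functions.

Cator and Groeneboom [9] took up the conjecture that longest increasing paths are governed by the same mechanism. They proved that, in the stationary Hammersley process, the variance of the flux and the deviation of a second class particle are of order $t^{2/3}$. They also noted where the analogy ends. The exit point maximizes the sum of two random processes, one from the sources and one from the interior, and in the plane these have the same size. Accordingly, the limit law of the flux is the Baik–Rains distribution [3], not the law of $\mathcal M$. We show that in high dimension the analogy becomes a limit theorem.

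Seen along the diagonal, the North–East restriction on a path is a speed limit. As in the model of Bakhtin, Cator and Khanin [4], we replace it by a quadratic cost. We take time to be discrete. Let $\omega_k$, $k\in\mathbb Z$, be independent Poisson processes of intensity 1 on $\mathbb R^d$. We call $\omega_k$ the $k$th *layer* and its points *$\alpha$-points*. A path $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\mathbb R^d$ has weight
$$H(\gamma)=\#\{0<k<n:\gamma_k\in\omega_k\}-\frac12\sum_{k=1}^n|\gamma_k-\gamma_{k-1}|^2 .$$
Let $A_n(x,y)$ be the largest weight of a path from $x$ to $y$, and put
$$\bar A_n(x,y)=A_n(x,y)+\frac{|x-y|^2}{2n},\qquad \mu=\lim_{n\to\infty}\frac{\mathbb E A_n(0,0)}n .$$
The limit exists by superadditivity.

The *sources* are oriented hyperplanes $\{x:u\cdot x=s\}$. The pairs $(u,s)$ form a Poisson process on $S^{d-1}\times\mathbb R$, independent of $\omega$, with intensity $a\,\nu(du)\,ds$. Here $\nu$ is a fixed nonzero finite measure and $a\ge1$. Counting the sources with signs gives
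$$N(x)=\sum_{(u,s)}\big(1_{\{s\le u\cdot x\}}-1_{\{s\le 0\}}\big),\qquad \mathbb EN(x)=a\,p\cdot x,\qquad p=\int u\,\nu(du).$$
The *flux* is
$$L(y,n)=\max_{x\in\mathbb R^d}\{N(x)+A_n(x,y)\},\tag{1.1}$$
and an *exit point* $Z(y,n)$ is any measurably chosen maximizer. The characteristic through the origin is $y=-anp$.

Heuristically, the centered sources contribute about $(a|x|)^{1/2}$ to (1.1), while leaving the characteristic by $x$ costs $|x|^2/(2n)$. These terms balance at the distance and height
$$\ell=(an^2)^{1/3},\qquad h=(a^2n)^{1/3}.\tag{1.2}$$
On this scale the sources converge to the continuous centered Gaussian field $B$ with
$$B(0)=0,\qquad \operatorname{Var}\{B(z)-B(z')\}=\int|u\cdot(z-z')|\,\nu(du).$$
Fields of this form appear in [15] in the limit of the maximum score estimator. If the fluctuations of $\bar A_n$ are $o(h)$, only $B$ and the paraboloid remain.

We prove that this is the case when $d\ge d_0$, for an absolute constant $d_0$. Theorem 6.1 then gives, for every $\nu$ and $a$,
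$$\Big(\frac{L(-anp,n)-\mu n+\frac12a^2|p|^2n}{h},\ \frac{Z(-anp,n)}{\ell}\Big)\xrightarrow{\ \mathcal D\ }\Big(\max_z,\ \operatorname*{argmax}_z\Big)\big\{B(z)-\tfrac12|z|^2\big\},\tag{1.3}$$
with convergence of all moments. For parallel sources, Theorem 7.1 shows that the second class particle, centered and divided by $(4an^2)^{1/3}$, converges in distribution to $\mathcal Z$. Both limits hold in every dimension if $a\to\infty$. For fixed $a$, the orders of magnitude found in [9] hold in every dimension (Corollary 6.2).

Two limitations should be stated. Simulations indicate that (1.3) should hold with fixed $a$ for every $d\ge2$; see [18] for $d=2$. We do not prove this, and our $d_0$ is very large. Also, the proofs use the quadratic cost, so they do not cover longest chains for the coordinatewise order.

For solvable planar models, the passage to $\mathcal M$ as the variance of the initial data grows is discussed by Chhita, Ferrari and Spohn [12]. Convergence to the directed landscape for some nonsolvable planar models has recently been announced by Armstrong and by Bou-Rabee, Yang and Zhang; see the account in [16], which also extends the method of [9]. The classical variance bound in general dimension is $n/\log n$ [7], and improvements for rotationally invariant first passage models are given in [1, 6]. For (1.3) we need variance $o(n^{2/3})$, and we have no analogue of Burke's theorem. We therefore prove the required bounds from the beginning.

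Section 2 shows that displacing the $\alpha$-points changes the optimal weight very little. The proof is an integration by parts in which only the meeting points of two paths survive; a Gaussian calculation in this spirit is made by Gu and Quastel [14]. Section 3 bounds the wandering of an optimal path in a single coordinate, and this is where the dimension enters. Section 4 combines the two. It borrows the averaging over displaced copies from [7], the comparison of copies separated by the wandering distance from [2, 10], and the use of record scales from [5]. Section 5 makes the bounds uniform in the endpoints, and Sections 6 and 7 contain the limit theorems.

**2. Displacing the $\alpha$-points.** We need arbitrary boundary conditions. Let $b:\mathbb R^d\times\mathbb R^d\to[-\infty,\infty)$ be not identically $-\infty$, with $\{b\ge c\}$ compact for every real $c$. We call
$$F(\omega)=\max_\gamma\{b(\gamma_0,\gamma_n)+H(\gamma)\}$$
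a *passage functional of duration $n$*. An example is $A_n(x,y)$. We fix a measurable choice $\gamma(\omega)$ of optimal path, and write $\Delta\gamma_k=\gamma_{k+1}-2\gamma_k+\gamma_{k-1}$. The following facts will be used repeatedly.

(a) $F$ takes values in a deterministic interval of length $n-1$, and all optimal paths lie in a deterministic compact set.

(b) Given the layers outside $(s,t)$, $F$ is a passage functional of duration $t-s$ of the remaining layers. Optimal paths restrict to optimal paths.

(c) On an optimal path, $|\Delta\gamma_k|\le2$, and $\Delta\gamma_k=0$ unless $\gamma_k\in\omega_k$. Indeed, moving $\gamma_k$ to the midpoint of its neighbors saves $|\Delta\gamma_k|^2/4$ and loses at most one point.

(d) Almost surely, the optimal path between any two $\alpha$-points is unique. Indeed, by (c) it is determined by its chain of $\alpha$-points, and the weights of two distinct chains differ by a nonconstant polynomial in the positions of their points.

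For a deterministic sequence $f=(f_0,\dots,f_n)$ in $\mathbb R^d$, define
$$\omega^f_k=\omega_k-f_k,\qquad F^f=F(\omega^f),\qquad \gamma^f=\gamma(\omega^f)+f .$$
Then $\omega^f$ has the law of $\omega$, and $\gamma^f$ collects points of $\omega$. If $F=A_n(0,0)$ and $f$ is affine with $f_0=x$ and $f_n=y$, then
$$F^f=\bar A_n(x,y).\tag{2.1}$$
In particular, $\bar A_n$ is stationary in $(x,y)$.

Put $\langle f,g\rangle=\sum_{k=1}^n(f_k-f_{k-1})\cdot(g_k-g_{k-1})$. Suppose that $f_0=f_n=0$ and that $\gamma$ is any optimal path for $F$. Trying the path $\gamma-f$ in $\omega^f$ gives
$$F^f\ge F+\langle f,\gamma\rangle-\tfrac12\langle f,f\rangle,\qquad \langle f,\gamma\rangle=-\sum_{0<k<n}f_k\cdot\Delta\gamma_k .\tag{2.2}$$

THEOREM 2.1. *Let $F$ be a passage functional of duration $n$. Let $0=t_0<\dots<t_J=n$ be integers, and let $f$ be affine on each interval $[t_{j-1},t_j]$. Then, for all real $\lambda$,*
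$$\mathbb E\,e^{\lambda(F^f-F)}\le\exp\Big(12J\lambda^2\max_k|f_k|\Big).$$

PROOF. For $0\le\varepsilon\le1$ write
$$F'=F^{\varepsilon f},\qquad \hat\gamma=\gamma(\omega^{\varepsilon f}),\qquad \gamma'=\hat\gamma+\varepsilon f,\qquad \psi(\varepsilon)=\mathbb E\,e^{\lambda(F'-F)} .$$
The value $F'$ does not depend on $f_0$ or $f_n$. So (2.2), applied in $\omega^{\varepsilon f}$, and (c) show that $F'$ is Lipschitz in $\varepsilon$ with a deterministic constant. They also show that its derivative, where it exists, is $-\sum_{0<k<n}f_k\cdot\Delta\hat\gamma_k$. Hence $\psi$ is absolutely continuous and, almost everywhere,
$$\psi'(\varepsilon)=-\lambda\sum_{0<k<n}f_k\cdot\mathbb E\big[e^{\lambda(F'-F)}\Delta\hat\gamma_k\big].\tag{2.3}$$

Fix $\varepsilon$ and $k$. Let $\omega+v$ denote $\omega$ with a point $v$ added to layer $k$, and put
$$\phi(v)=F(\omega+v)-F(\omega),\qquad \phi'(v)=F'(\omega+v)-F'(\omega).$$
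Fixing all vertices but the $k$th, we see that $\phi$ and $\phi'$ are suprema of functions $(c-|v-v_0|^2)_+$ with $c\le1$. They are therefore 2-Lipschitz with values in $[0,1]$. By (a) they have compact support.

At points of differentiability,
$$\nabla\phi(v)=1_{\{\gamma_k=v\}}\Delta\gamma_k,\qquad \nabla\phi'(v)=1_{\{\gamma'_k=v\}}\Delta\hat\gamma_k,\tag{2.4}$$
where the paths are those of $\omega+v$. To see this, suppose first that the optimal path uses $v$. Moving its $k$th vertex together with $v$ gives a smooth minorant of the function, which touches it at $v$ and has the stated gradient. If the optimal path does not use $v$, the function takes its minimum value 0 at $v$.

We use Mecke's formula $\mathbb E\sum_{v\in\omega_k}g(v,\omega)=\int\mathbb Eg(v,\omega+v)\,dv$; see [17], Theorem 4.1. By (c), $\Delta\hat\gamma_k=\sum_{v\in\omega_k}1_{\{\gamma_k'=v\}}\Delta\hat\gamma_k$. So, with $w=\phi'-\phi$,
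$$\mathbb E\big[e^{\lambda(F'-F)}\Delta\hat\gamma_k\big]=\mathbb E\Big[e^{\lambda(F'-F)}\int e^{\lambda w}\,\nabla\phi'\,dv\Big].$$
Write $\phi'=(\phi\wedge\phi')+w_+$. The field $e^{\lambda w}\nabla w_+$ is the gradient of a compactly supported Lipschitz function, so its integral vanishes. Integrating the other term by parts gives
$$\int e^{\lambda w}\,\nabla\phi'\,dv=-\lambda\int(\phi\wedge\phi')\,e^{\lambda w}\,\nabla w\,dv .$$
Where $\phi\wedge\phi'>0$, both optimal paths of $\omega+v$ use $v$. Moreover $|\nabla w|\le4$. By (2.4) and a second use of Mecke's formula,
$$\big|\mathbb E\big[e^{\lambda(F'-F)}\Delta\hat\gamma_k\big]\big|\le4|\lambda|\,\mathbb E\big[e^{\lambda(F'-F)}1_{E_k}\big],\qquad E_k=\{\gamma_k=\gamma'_k\in\omega_k,\ \Delta\gamma_k\ne\Delta\hat\gamma_k\}.$$

At most $3J$ of the events $E_k$ occur. Since $f$ is affine on $[t_{j-1},t_j]$, both $\gamma$ and $\gamma'$ are optimal in $\omega$ between any two of their vertices in this interval. Also $\Delta\hat\gamma_k=\Delta\gamma'_k$ in its interior. By (d), the paths agree between their first and last common $\alpha$-points in $(t_{j-1},t_j)$. So each open interval contributes at most two values of $k$, and the times $t_j$ contribute at most $J-1$ more.

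Now (2.3) gives $\psi'\le12J\lambda^2\max_k|f_k|\,\psi$. Since $\psi(0)=1$, the theorem follows. $\square$

**3. Transversal fluctuations at a record time.** In this section and the next, $\chi\in(0,1/3]$ is fixed. Constants $C$ are absolute, and constants $C_\chi$ depend only on $\chi$. Neither depends on $d$.

Let $\sigma_n$ be the smallest $\sigma\ge1$ such that every passage functional of duration at most $n$ satisfies
$$\mathbb E\,e^{\lambda(F-\mathbb EF)}\le e^{\lambda^2\sigma^2},\qquad|\lambda|\le1/\sigma.\tag{3.1}$$
Then (3.1) also holds for all $\sigma\ge\sigma_n$. We have $\sigma_1=1$, and $\sigma_n\le n$ by (a) and Hoeffding's lemma.

Call $n$ a *record* if $\sigma_m/m^\chi\le\sigma_n/n^\chi$ for all $m\le n$. In the rest of this section $n$ is a record, and we write
$$\sigma=\sigma_n,\qquad s_m=\sigma(m/n)^\chi .$$
Thus $s_m\ge\sigma_m$ and $s_m\ge m^\chi$ for $m\le n$.

LEMMA 3.1. *If $F$ has duration $m\le n$ and $J\ge1$ is an integer, then*
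$$\mathbb P\{|F-\mathbb EF|>6s_mJ^{1-\chi}\}\le2e^{-J}.$$

PROOF. For $J\ge m$ the event is empty, by (a). Otherwise divide the $m-1$ layers into $J$ groups of consecutive layers. This can be done so that each group is the interior of a time interval of length at most $m'=\lceil(m-1)/J\rceil+1$. Since $m'\le\min(m,3m/J)$, we have $\sigma_{m'}\le s:=3s_mJ^{-\chi}$.

Reveal the groups in order. The $j$th martingale difference of $F$ is a conditional expectation of $F-\mathbb E_jF$, where $\mathbb E_j$ integrates over group $j$. By (b), (3.1) and Jensen's inequality, its conditional moment generating function at $\pm1/s$ is at most $e$. Hence $\mathbb Ee^{\pm(F-\mathbb EF)/s}\le e^J$. Apply Markov's inequality at level $2Js$. $\square$

This tail is lighter than exponential. The best of $e^{O(d)}$ copies of $F$ therefore exceeds the mean by only $O(\sigma d^{1-\chi})$, and this gain has to pay for the wandering in all $d$ coordinates. Denote the deviation of a path from its chord by
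$$\gamma^\circ_k=\gamma_k-\gamma_0-\frac kn(\gamma_n-\gamma_0).$$

LEMMA 3.2. *For every passage functional of duration $n$ there is a deterministic coordinate vector $e$ such that*
$$\mathbb E\max_k\,(e\cdot\gamma^\circ_k)^2\le r^2:=C_\chi\,n\sigma d^{-\chi}.$$

PROOF. Let $s<k<t$ and $m=t-s$. Let $Y$ be the deviation of $\gamma_k$ from the chord joining $\gamma_s$ to $\gamma_t$. We first show that
$$\mathbb E|Y|^2\le C\,m\,s_m\,d^{1-\chi}.\tag{3.2}$$
By (b), it suffices to prove this when $[s,t]=[0,m]$, for a functional of duration $m$ and any choice of its optimal path.

Let $\tau_j=(j\wedge k)(m-j\vee k)/m$. For $\theta\in\mathbb R^d$ we have $\langle\tau\theta,\gamma\rangle=\theta\cdot Y$ and $\langle\tau\theta,\tau\theta\rangle\le m|\theta|^2/4$. Choose a $\frac12$-net $\mathcal N$ of the unit sphere with at most $5^d$ points, so that $|Y|\le2\max_{u\in\mathcal N}u\cdot Y$. By (2.2), for any $\rho>0$,
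$$|Y|\le\frac2\rho\max_{u\in\mathcal N}\big(F^{\rho\tau u}-F\big)+\frac{m\rho}4 .$$
At most $5^d+1\le e^{2d}$ functionals occur on the right, and all have the law of $F$. Apply Lemma 3.1 with $J=2d+i$, $i\ge0$, and take a union bound. This shows that the maximum has $L^2$ norm at most $Cs_md^{1-\chi}$. The choice $\rho^2=s_md^{1-\chi}/m$ gives (3.2).

Now bisect $[0,n]$ repeatedly at integer times. At level $l\ge0$, at most $2^l$ intervals $I$ remain to be bisected, each of length at most $2^{1-l}n$. Let $Y_I$ be the deviation at the bisection time of $I$. For each coordinate $i$,
$$\max_k|\gamma^\circ_{k,i}|\le\sum_{l\ge0}\Big(\sum_{I\text{ at level }l}Y_{I,i}^2\Big)^{1/2}.$$
Minkowski's inequality and (3.2) give
$$\Big(\sum_{i=1}^d\mathbb E\max_k|\gamma^\circ_{k,i}|^2\Big)^{1/2}\le\sum_{l\ge0}\Big(\sum_{I\text{ at level }l}\mathbb E|Y_I|^2\Big)^{1/2}\le C\sum_{l\ge0}\big(2^{-l\chi}n\sigma d^{1-\chi}\big)^{1/2}.$$
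Take the coordinate that contributes least to the left side. $\square$

We also need to know that $\sigma$ is comparable to a standard deviation.

LEMMA 3.3. *There is $\delta=\delta(\chi)>0$ such that, if $n\ge2^{1/\chi}$, some passage functional of duration $n$ has $\operatorname{Var}F\ge\delta^2\sigma^2$.*

PROOF. Let $F$ have duration $n$ and put $X=F-\mathbb EF$. Lemma 3.1 gives $\|Xe^{2|X|/\sigma}\|_2\le C_\chi\sigma$. If $\|X\|_2\le\delta\sigma$ and $|\lambda|\le2/\sigma$, then
$$\mathbb Ee^{\lambda X}\le1+\tfrac12\lambda^2\,\mathbb E\big[X^2e^{2|X|/\sigma}\big]\le1+\tfrac12C_\chi\delta\lambda^2\sigma^2 .$$
For $\delta=1/(2C_\chi)$, this gives (3.1) with $\sigma/2\ge1$ in place of $\sigma$. If that held for every $F$ of duration $n$, we would have $\sigma_n\le\max(\sigma_{n-1},\sigma/2)$. This is impossible, since $\sigma_{n-1}\le s_{n-1}<\sigma$. $\square$

**4. Fluctuations without sources.** We first show that functionals whose optimal paths rarely meet are nearly uncorrelated.

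LEMMA 4.1. *Let $\Pi$ be a Poisson process on finitely many bounded regions. Let $F=\max_{c\subset\Pi}\Phi(c)$ and $F'=\max_{c\subset\Pi}\Phi'(c)$, where $\Phi$ and $\Phi'$ are deterministic measurable functions of finite sets. Suppose that $F$ and $F'$ satisfy (3.1) with $\sigma=s$, and that they have disjoint maximizers with probability at least $1-\eta$. Then, for every $J\ge2$,*
$$\operatorname{Cov}(F,F')\le Cs^2(\log J)^2(\eta+1/J).$$

PROOF. We may assume that both means are zero. By Hoeffding's identity,
$$\operatorname{Cov}(F,F')=\iint K(x,x')\,dx\,dx',\qquad K(x,x')=\operatorname{Cov}\big(1_{\{F>x\}},1_{\{F'>x'\}}\big).$$
The events $\{F>x\}$ and $\{F'>x'\}$ are increasing. When they occur, they are witnessed by the maximizers. The BK inequality for Poisson processes [8] states that the probability of two increasing events occurring disjointly is at most the product of their probabilities. Hence $K\le\eta$.

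By (3.1), we also have $|K(x,x')|\le\exp\{1-(|x|\vee|x'|)/s\}$. Use the first bound where $|x|\vee|x'|\le s\log J$, and the second elsewhere. $\square$

THEOREM 4.2. (i) *In every dimension, $\sigma_n\le Cn^{1/3}$.*

(ii) *For every $\chi\in(0,1/3]$ there is $d(\chi)$ such that $\sigma_n\le C_\chi n^\chi$ whenever $d\ge d(\chi)$.*

PROOF. Let $J\ge2$ be an integer, to be chosen depending only on $\chi$. Let $n\ge n_0=\max(J,2^{1/\chi})$ be a record. Take $F$ from Lemma 3.3, and $e$ and $r$ from Lemma 3.2. We construct $J$ copies of $F$ that are nearly uncorrelated, and then compare them with $F$.

Put $t_j=\lfloor jn/J\rfloor$. Let $\pi$ be the piecewise linear interpolation, at the times $t_j$, of $k\mapsto(k/n)(1-k/n)$. It differs from this parabola by at most $J^{-2}$, and
$$\pi_0=\pi_n=0,\qquad0\le\pi\le\tfrac14,\qquad\sum_k|\Delta\pi_k|\le\frac2n,\qquad\langle\pi,\pi\rangle\le\frac1n.\tag{4.1}$$
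With $\rho=J^3r$, define
$$f^{(i)}=i\rho\,\pi\,e,\qquad F_i=F^{f^{(i)}},\qquad\gamma^{(i)}=\gamma^{f^{(i)}},\qquad\bar F=\frac1J\sum_{i=1}^JF_i .$$
Let the $j$th group consist of the layers $k<n$ with $(j-1)/J<k/n\le j/J$.

Fix $i\ne i'$. Each of the paths $\gamma^{(i)}-f^{(i)}$ and $\gamma^{(i')}-f^{(i')}$ has the law of $\gamma$. By Chebyshev's inequality, with probability at least $1-2J^{-2}$ both stay within $\rho J^{-2}$ of their chords in direction $e$.

On this event, suppose that $\gamma_k^{(i)}=\gamma_k^{(i')}$. Project on $e$ and divide by $(i'-i)\rho$. This gives $|P(k/n)|\le3J^{-2}$, where $P$ is a random monic quadratic polynomial that does not depend on $k$. So $k/n$ is within $\sqrt3/J$ of the real part of a root of $P$, and the two paths meet in at most 10 groups. Therefore
$$\sum_{j=1}^J\mathbb P\{\gamma^{(i)}\text{ and }\gamma^{(i')}\text{ meet in group }j\}\le11.\tag{4.2}$$

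Let $\operatorname{Cov}_j$ denote covariance given all layers outside group $j$. By (b), Lemma 4.1 applies conditionally to $F_i$ and $F_{i'}$, with $s=3\sigma J^{-\chi}$. The maximizers are the sets of $\alpha$-points of group $j$ on the two paths. For $i\ne i'$ we use (4.2), and for $i=i'$ we take $\eta=1$. The Efron–Stein inequality then gives
$$\operatorname{Var}\bar F\le\frac1{J^2}\sum_{i,i'}\sum_{j=1}^J\mathbb E\operatorname{Cov}_j(F_i,F_{i'})\le C\sigma^2J^{-2\chi}(\log J)^2 .$$
Choose $J$ so that the right side is at most $\delta^2\sigma^2/4$. Since $\operatorname{Var}F\ge\delta^2\sigma^2$, we conclude that
$$\tfrac12\delta\sigma\le\max_i\|F_i-F\|_2.\tag{4.3}$$

We bound the right side in two ways. First, Theorem 2.1 and (4.1) give
$$\|F_i-F\|_2^2\le24J\max_k|f^{(i)}_k|\le6J^5r.\tag{4.4}$$
Second, write $f=f^{(i)}$. Applying (2.2) in $\omega$ with $f$, and in $\omega^f$ with $-f$, gives
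$$|F_i-F|\le|\langle f,\gamma(\omega)\rangle|+|\langle f,\gamma(\omega^f)\rangle|+\tfrac12\langle f,f\rangle .$$
Since $\langle f,\gamma\rangle=-\sum_k\Delta f_k\cdot\gamma_k^\circ$, Lemma 3.2 and (4.1) yield
$$\|F_i-F\|_2\le5J^8r^2/n.\tag{4.5}$$

Recall that $r^2=C_\chi n\sigma d^{-\chi}$. From (4.3) and (4.4) we get $\sigma^4\le C_\chi n\sigma$. So $\sigma_n\le C_\chi n^{1/3}$ at every record $n\ge n_0$.

From (4.3) and (4.5) we get $\sigma\le C_\chi\sigma d^{-\chi}$. So, if $d$ is large enough, there is no record $n\ge n_0$ at all.

Finally, for arbitrary $n$, the maximum of $\sigma_m/m^\chi$ over $m\le n$ is attained at a record. It is at most $n_0$ if this record is less than $n_0$. This proves (ii), and the choice $\chi=1/3$ proves (i). $\square$

**5. Uniform bounds.** From now on, $d_0=d(1/5)$, and
$$\kappa=\tfrac14\ \text{ if }d\ge d_0,\qquad\kappa=\tfrac13\ \text{ otherwise.}$$
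The notation $\lesssim$ allows constants that depend on $d$, on $\nu$ and on the order $q$ of a moment, but not on $n$ or $a$.

LEMMA 5.1. *For every $q\ge1$,*
$$\Big\|\sup_{x,y}\frac{|\bar A_n(x,y)-\mu n|}{1+n^{-2/3}(|x|+|y|)}\Big\|_q\lesssim n^\kappa .$$

PROOF. The field $\bar A_n$ is continuous. By (2.1) and Theorem 2.1, it has sub-Gaussian increments for the metric $(|x-x'|\vee|y-y'|)^{1/2}$. The entropy bound for such fields ([19], Section 2.2) gives
$$\Big\|\sup_{|x|,|y|\le T}|\bar A_n(x,y)-\bar A_n(0,0)|\Big\|_q\lesssim\sqrt T.\tag{5.1}$$

Put $g_n=\mathbb EA_n(0,0)$. We claim that, for $T\ge1$,
$$\Big\|\sup_{|x|,|y|\le Tn^{2/3}}|\bar A_n(x,y)-g_n|\Big\|_q\lesssim n^\kappa\sqrt T.\tag{5.2}$$
For $\kappa=1/3$ this follows from (5.1) and Theorem 4.2(i).

For $d\ge d_0$, cover the region by $\lesssim(Tn^{2/3})^{2d}$ unit cubes. By stationarity, (5.1) and Theorem 4.2(ii), the supremum over each cube has $L^q$ norm $\lesssim n^{1/5}$. The left side of (5.2) is therefore $\lesssim n^{1/5}(Tn^{2/3})^{2d/q}$. This proves (5.2) for large $q$, and hence for all $q$.

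Summing (5.2) over dyadic $T$ proves the lemma with $g_n$ in place of $\mu n$. Let $\Xi$ be the corresponding supremum. Let $\Xi'$ be its analogue for the time interval $[n,2n]$, and put $S=\Xi+\Xi'$. Cutting a path at time $n$ gives
$$A_{2n}(0,0)\le1+2g_n+\max_z\Big\{S(1+n^{-2/3}|z|)-\frac{|z|^2}n\Big\}=1+2g_n+S+\frac{S^2}{4n^{1/3}} .$$
Together with superadditivity, this shows that $0\le g_{2n}-2g_n\lesssim n^\kappa$. Hence
$$0\le\mu n-g_n=\sum_{i\ge0}2^{-i-1}\big(g_{2^{i+1}n}-2g_{2^in}\big)\lesssim n^\kappa.\qquad\square$$

**6. Limit distribution of the flux and the exit point.** The intensity $a=a_n\ge1$ may now depend on $n$. With $\ell$ and $h$ as in (1.2), define, for $w\in\mathbb R^d$,
$$M_n(w)=\frac{L(\ell w-anp,n)-\mu n+\frac12a^2|p|^2n-a\ell\,p\cdot w}{h},\qquad V_n(w)=\frac{Z(\ell w-anp,n)}\ell .$$
Let $M(w)$ and $V(w)$ be the maximum and the location of the maximum of $z\mapsto B(z)-\frac12|z-w|^2$.

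THEOREM 6.1. *Suppose that $d\ge d_0$ or that $a_n\to\infty$. Then the finite dimensional distributions of $(M_n,V_n)$ converge to those of $(M,V)$, with convergence of all moments.*

PROOF. Substitute $x=\ell z$ in (1.1), and note that $\ell^2/n=h$. We find that $M_n(w)$ is the maximum, and $V_n(w)$ a maximizer, of
$$z\mapsto B_n(z)-\tfrac12|z-w|^2+R_n(z,w),\tag{6.1}$$
where
$$B_n(z)=\frac{N(\ell z)-a\ell\,p\cdot z}h,\qquad R_n(z,w)=\frac{\bar A_n(\ell z,\ell w-anp)-\mu n}h .$$

Put $\varepsilon_n=\sup_{z,w}|R_n(z,w)|/(1+|z|+|w|)$. Lemma 5.1 and the stationarity of $\bar A_n$ give
$$\|\varepsilon_n\|_q\lesssim a^{-1/3}n^{\kappa-1/3}.\tag{6.2}$$
This is always bounded, and it tends to zero under either hypothesis.

Since $a\ell=h^2$, the variable $hB_n(z)$ is the integral of $1_{\{s\le u\cdot z\}}-1_{\{s\le0\}}$ against a compensated Poisson process of intensity $h^2\nu(du)\,ds$. For $|z|\le T$, only points with $|s|\le T$ contribute. The sets $\{(u,s):s\le u\cdot z\}$ form a VC class. We can therefore apply the Donsker theorem and the maximal inequality for such classes, with a Poisson sample size ([19], Sections 2.6, 2.14 and 3.5). They give $B_n\to B$ in distribution, uniformly on compact sets, and
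$$\Big\|\sup_{|z|\le T}|B_n(z)|\Big\|_q\lesssim\sqrt T,\qquad T\ge1 .$$
Consequently
$$Q_n=1+\varepsilon_n+\sup_z\frac{|B_n(z)|}{1+|z|}$$
is bounded in every $L^q$, and $B$ grows at most linearly.

Suppose that the value of (6.1) at $z$ is within 1 of the maximum. Comparing it with the value at $w$ gives $\frac12|z-w|^2\le Q_n(2+|z-w|+4|w|)$, and hence
$$|z-w|\le4Q_n+3\sqrt{Q_n|w|}.\tag{6.3}$$
So, for fixed $w$, $V_n(w)$ and $M_n(w)$ are bounded in every $L^q$.

Next we check that $V(w)$ is almost surely unique. Every maximizer is a subgradient at $w$ of the convex function
$$w\mapsto\max_z\{B(z)-\tfrac12|z|^2+w\cdot z\}.$$
The maximizer is therefore unique for almost every $w$. Since $B$ has stationary increments, the probability of uniqueness does not depend on $w$, so it equals 1.

By (6.3), we may restrict $z$ to a large ball, at the cost of an arbitrarily small probability. On that ball, (6.1) converges in distribution to $B(z)-\frac12|z-w|^2$, uniformly in $z$ and jointly for finitely many $w$. The maximum and its location are continuous functionals at any continuous function with a unique maximizer. This proves convergence in distribution, and the $L^q$ bounds give convergence of moments. $\square$

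REMARK. Take $\nu=\delta_{e_1}$, so that the sources are parallel and $B(z)=W(z_1)$. Under the hypotheses of Theorem 6.1, Brownian scaling gives
$$\frac{L(-ane_1,n)-(\mu-\frac12a^2)n}{(2a^2n)^{1/3}}\xrightarrow{\ \mathcal D\ }\mathcal M,\qquad\frac{Z(-ane_1,n)}{(4an^2)^{1/3}}\xrightarrow{\ \mathcal D\ }\mathcal Z\,e_1 .$$
In particular, $\operatorname{Var}L(-ane_1,n)\sim(2a^2n)^{2/3}\operatorname{Var}\mathcal M$. Up to scaling, the first coordinate of $V$ is the jump process studied in [13].

The orders of magnitude need neither hypothesis.

COROLLARY 6.2. *For every $d\ge1$ and fixed $a$, both $n^{-2/3}\operatorname{Var}L(-anp,n)$ and $n^{-2/3}\,\mathbb E|Z(-anp,n)|$ are bounded away from zero and infinity as $n\to\infty$.*

PROOF. The $L^q$ bounds that follow from (6.2) and (6.3) hold in every dimension. They give the upper bounds.

For the lower bounds, choose $z_0$ with $\nu\{u:|u\cdot z_0|>1\}>0$. Let $U_n$ be the contribution to $B_n(z_0)$ of the sources at distance more than $\ell$ from the origin. It is asymptotically normal with positive variance. It is independent of the triple
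$$\Big(B_n(z_0)-U_n,\ \sup_{|z|\le1}|B_n(z)|,\ \varepsilon_n\Big),$$
which is tight.

Fix $c$ and take $w=0$. With probability bounded away from zero, $U_n$ is so large that the value of (6.1) at $z_0$ exceeds both $c$ and the maximum over the unit ball. On this event $|V_n(0)|>1$ and $M_n(0)>c$. Taking $c=1+\sup_n\mathbb EM_n(0)$ proves both lower bounds. $\square$

**7. The second class particle.** Let $\nu=\delta_{e_1}$. As in [9], we create a second class particle by adding a source at the origin, here the hyperplane $\{x_1=0\}$. Let $L^+$ be the flux for the initial condition $N(x)+1_{\{x_1\ge0\}}$, and put
$$D_n(y)=L^+(ye_1,n)-L(ye_1,n)\in[0,1],\qquad y\in\mathbb R .$$
In the planar Hammersley process, the corresponding difference jumps from 0 to 1 at the second class particle. Here it need not be monotone, so we follow both ends of the transition:
$$X^-(n)=\inf\{y:D_n(y)>0\},\qquad X^+(n)=\sup\{y:D_n(y)<1\}.$$
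Note that $X^-(n)\le X^+(n)$.

THEOREM 7.1. *Suppose that $d\ge d_0$ or that $a_n\to\infty$. Then*
$$\frac{\big(X^-(n)+an,\ X^+(n)+an\big)}{(4an^2)^{1/3}}\xrightarrow{\ \mathcal D\ }(\mathcal Z,\mathcal Z),$$
*with convergence of all moments.*

PROOF. Write $\xi_n^\pm=(X^\pm(n)+an)/\ell$, and identify $w\in\mathbb R$ with $we_1$. The extra source adds $h^{-1}1_{\{z_1\ge0\}}$ to (6.1), and $h\ge1$. So $D_n(\ell w-an)=1$ if some maximizer of (6.1) has $z_1\ge0$. Likewise $D_n(\ell w-an)=0$ if every $z$ whose value is within $1/h$ of the maximum has $z_1<0$.

For $|w|>25Q_n$, (6.3) gives $|z-w|<|w|$, so that $z_1$ has the sign of $w$. Hence $|\xi_n^\pm|\le25Q_n$, which gives the moment bounds.

Now $B_n$ is a function of one variable. Define
$$\Gamma_n(w)=\max_{z\ge0}\{B_n(z)-\tfrac12z^2+wz\}-\max_{z\le0}\{B_n(z)-\tfrac12z^2+wz\}.$$
This function is nondecreasing in $w$. Put $\eta_n=140\,\varepsilon_nQ_n+1/h$. We claim that, for all $w$,
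$$\Gamma_n(w)>\eta_n\ \Longrightarrow\ D_n(\ell w-an)=1,\qquad\Gamma_n(w)<-\eta_n\ \Longrightarrow\ D_n(\ell w-an)=0.\tag{7.1}$$

To see this, note that (6.3) also holds when $R_n$ is removed from (6.1). If $|w|>25Q_n$, then $\Gamma_n(w)$ has the sign of $w$, and (7.1) follows from what we have just shown. If $|w|\le25Q_n$, all points within 1 of the maximum in either problem satisfy $|z|\le44Q_n$. At such points $|R_n(z,w)|\le70\,\varepsilon_nQ_n$, which again gives (7.1).

Fix $w$. By (7.1) and the monotonicity of $\Gamma_n$,
$$\mathbb P\{\xi_n^+\le w\}\ge\mathbb P\{\Gamma_n(w)>\eta_n\},\qquad\mathbb P\{\xi_n^-\ge w\}\ge\mathbb P\{\Gamma_n(w)<-\eta_n\}.$$
By (6.2), $\eta_n\to0$ in probability. As in the proof of Theorem 6.1, $\Gamma_n(w)$ converges in distribution to the same functional of $W$. This limit has the sign of the first coordinate of $V(w)$, which is distributed as $w+4^{1/3}\mathcal Z$. By the symmetry of $\mathcal Z$,
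$$\liminf_{n\to\infty}\mathbb P\{\xi_n^+\le w\}\ge\mathbb P\{4^{1/3}\mathcal Z<w\},\qquad\liminf_{n\to\infty}\mathbb P\{\xi_n^-\ge w\}\ge\mathbb P\{4^{1/3}\mathcal Z>w\}.$$

Since $\xi_n^-\le\xi_n^+$ and $\mathcal Z$ has a density, both $\xi_n^-$ and $\xi_n^+$ converge in distribution to $4^{1/3}\mathcal Z$. Their difference is nonnegative, and by the moment bounds its mean tends to zero. This gives the joint convergence. $\square$

REMARK. The assumption $d\ge d_0$ enters Theorems 6.1 and 7.1 only through $\varepsilon_n\to0$. They therefore hold with fixed $a$ in any dimension where the supremum in Lemma 5.1 is $o_p(n^{1/3})$. This estimate is what we have not proved for $2\le d<d_0$.
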